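\documentclass[11pt]{amsart}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}
\usepackage{enumerate, amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Tight bounds for monochromatic cycle partitions in local and mean colourings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An edge colouring is $r$-local if every vertex sees at most $r$ colours and $r$-mean if this holds on average. We prove that every $r$-mean coloured complete graph, whatever its order, has a vertex partition into $O(r \log r)$ monochromatic cycles. This improves a theorem of Conlon and Stein on local colourings and answers their question about mean colourings. We also construct complete graphs, with only $r$ colours in total, which require $\Omega(r \log r)$ cycles. This determines the order of magnitude in both problems and in the original problem of Erd\H{o}s, Gy\'arf\'as and Pyber.
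\end{abstract}

\maketitle

\section{Introduction}

Erd\H{o}s, Gy\'arf\'as and Pyber~\cite{EGP91} proved that whenever the edges of $K_n$ are coloured with $r$ colours, its vertex set has a partition into $O(r^2 \log r)$ monochromatic cycles. Here and throughout, single vertices and edges count as cycles. They conjectured that $r$ cycles are enough. Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy and Szemer\'edi~\cite{GRSS06} used the regularity lemma to lower the bound to $O(r \log r)$, provided that $n$ is sufficiently large in terms of $r$.

The conjecture is true for $r = 2$, by a theorem of Bessy and Thomass\'e~\cite{BT10}, but Pokrovskiy~\cite{P14} showed that $r+1$ cycles may be needed for each $r \geq 3$. Recently, Li and Wang~\cite{LW26} showed that no linear bound holds, by constructing $r$-colourings which require $(1-o(1)) r \log\log r$ monochromatic paths. This left the order of magnitude between $r \log\log r$ and $r \log r$ for large $n$.

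Conlon and Stein~\cite{CS16} studied the problem when the total number of colours is unrestricted. Say that a vertex \emph{sees} a colour if it is incident with an edge of that colour, and that a colouring is \emph{$r$-local} if no vertex sees more than $r$ colours. Their main theorem is that every $r$-locally coloured complete graph has a partition into $O(r^2 \log r)$ monochromatic cycles. For $n$ sufficiently large in terms of $r$, this was improved to $2r^2$ by Lang and Stein~\cite{LS17} and to $O(r \log r)$ by S\'ark\"ozy~\cite{S20}. To our knowledge, $O(r^2 \log r)$ has remained the best bound valid for all $n$, even for ordinary $r$-colourings.

More generally, following Caro~\cite{C92}, a colouring is \emph{$r$-mean} if the average number of colours seen by a vertex is at most $r$. Conlon and Stein asked whether the number of cycles can still be bounded by a function of $r$, and showed that it can for $r = 2$. The case $r = 3$ was recently settled by Bir\'o, Lang, Martin, Mota, Pokrovskiy, Ruszink\'o and S\'ark\"ozy~\cite{BLMMPRS26}. Our first theorem answers the question for every $r$, with a bound of $O(r \log r)$ and no assumption on $n$.

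\begin{theorem} \label{thm:upper}
There is an absolute constant $C$ such that, for all $r \geq 2$ and all $n$, the vertex set of every $r$-mean coloured $K_n$ has a partition into at most $C r \log r$ monochromatic cycles.
\end{theorem}

Our second theorem shows that this is best possible up to the constant, even for ordinary colourings and even if paths are allowed in place of cycles.

\begin{theorem} \label{thm:lower}
There is an absolute constant $c > 0$ such that, for all integers $r \geq 2$ and $n \geq r^2$, some $r$-colouring of $K_n$ has no vertex partition into fewer than $c r \log r$ monochromatic paths.
\end{theorem}

Every $r$-colouring is $r$-local and every $r$-local colouring is $r$-mean. Hence, for each $n \geq r^2$, the number of cycles needed in the worst case is $\Theta(r \log r)$ in all three settings.

Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}. The proof follows the absorbing strategy of~\cite{EGP91} and~\cite{CS16}, but replaces each of its exponential losses by a polynomial one. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}, by adding a second round of random choices to a construction of Li and Wang. In the final section, we obtain a tight bound for complete bipartite graphs and mention what remains open. Logarithms are natural, and we do not optimise constants.

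\section{$r$-mean colourings} \label{sec:upper}

To prove Theorem~\ref{thm:upper}, we set aside a monochromatic absorbing graph, cover most other vertices greedily and then cover the rest with the help of vertices from the absorbing graph. We start with this last step, which is the main difficulty.

We write $s(v)$ for the number of colours seen by $v$ and put $s(U) = \sum_{v \in U} s(v)$. These quantities cannot increase when we pass to a subgraph. We write $N_c(v)$ for the neighbourhood of $v$ in colour $c$. A cycle \emph{alternates} between disjoint sets $A$ and $B$ if it has at least one edge and all of its edges go between $A$ and $B$. Such a cycle has equally many vertices in the two sets.

The corresponding lemma in~\cite{CS16} uses $r^2$ cycles, needs $|A|/|B| \geq r^{r+3}$ and assumes that the vertices on both sides see at most $r$ colours. In the version below, a single vertex of $B$ may see a positive proportion of $|A|$ colours.

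\begin{lemma} \label{lem:patching}
There is an absolute constant $\gamma > 0$ with the following property. Let $r \geq 1$ and let the complete bipartite graph between $A$ and $B$ be edge coloured so that $s(a) \leq r$ for all $a \in A$ and $s(B) \leq \gamma r^{-10} |A|$. Then, provided $A \neq \emptyset$, the set $B$ can be covered by at most $12r$ disjoint monochromatic cycles which alternate between $A$ and $B$.
\end{lemma}

The idea is to choose twelve random vertices $a_1, \dots, a_{12}$ of $A$ and to build one cycle for each of the at most $12r$ sets $N_c(a_i)$. As in dependent random choice (see~\cite{FS11}), two vertices in such a set tend to have many common neighbours. An independence number argument like that of~\cite{EGP91} covers the set by rather few paths, and we join these paths using a small set of vertices chosen in advance for each colour. All thresholds are measured against the number of vertices of $A$ that see the colour in question.

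\begin{proof}[Proof of Lemma~\ref{lem:patching}]
We may assume that $B \neq \emptyset$. For each colour $c$ that occurs, let $w_c$ be the number of vertices of $A$ which see $c$ and let $\theta_c = w_c^{1/11} \geq 1$. Since $\sum_c w_c \leq r|A|$, H\"older's inequality shows that every set $\mathcal{C}$ of colours satisfies
\begin{equation} \label{eq:holder}
\frac{1}{|A|} \sum_{c \in \mathcal{C}} \theta_c^{10} \leq \left( \frac{r^{10} |\mathcal{C}|}{|A|} \right)^{1/11}
\quad \text{and} \quad
\frac{1}{|A|} \sum_{c \in \mathcal{C}} w_c^{1/2} \leq \left( \frac{r |\mathcal{C}|}{|A|} \right)^{1/2}.
\end{equation}
There are at most $s(B)$ colours in total, so, in particular,
\begin{equation} \label{eq:allcolours}
\frac{1}{|A|} \sum_{c} \theta_c^{10} \leq \gamma^{1/11}.
\end{equation}
For $b \in B$, put $\tau_b = r^{10} s(b)/|A|$, so that $\sum_{b \in B} \tau_b \leq \gamma$.

\smallskip
\noindent
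\emph{Step 1: choosing centres.}
For each colour $c$, we construct a set $Z_c \subseteq B$ of \emph{centres}, starting from the empty set. Call $a \in A$ \emph{$c$-saturated} if $|N_c(a) \cap Z_c| \geq \theta_c^2$. As long as some $b \in B \setminus Z_c$ has at least $\theta_c^{10}$ neighbours in colour $c$ which are not $c$-saturated, add $b$ to $Z_c$. Each addition increases
\[ \sum_{a \in A} \min \left\{ |N_c(a) \cap Z_c|, \lceil \theta_c^2 \rceil \right\} \]
by at least $\theta_c^{10}$, and this sum never exceeds $w_c \lceil \theta_c^2 \rceil \leq 2\theta_c^{13}$. The process therefore stops with $|Z_c| \leq 2\theta_c^3$.

Let $a \in A$ and $b \in B$ and let $c$ be the colour of $ab$. We say that $a$ is \emph{good} for $b$ if
\begin{enumerate}[(a)]
\item $|N_c(b)| \geq \theta_c^{10}$,
\item $b \in Z_c$ or $a$ is $c$-saturated, and
\item $|N_c(b) \cap N_c(z)| \geq \theta_c^4$ for every $z \in N_c(a) \cap Z_c$.
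\end{enumerate}
Fix $b$ and $c$. At most $\theta_c^{10}$ vertices $a \in N_c(b)$ violate (a), and at most $\theta_c^{10}$ violate (b), because the process has stopped. At most $|Z_c| \theta_c^4 \leq 2\theta_c^{10}$ violate (c), since each of these lies in a set $N_c(b) \cap N_c(z)$ with $z \in Z_c$ which has fewer than $\theta_c^4$ elements. Applying~\eqref{eq:holder} to the colours seen by $b$, we find that a uniformly random $a \in A$ fails to be good for $b$ with probability at most $4\tau_b^{1/11}$.

\smallskip
\noindent
\emph{Step 2: the random choice.}
With $c$ again denoting the colour of $ab$, define $\lambda(a,b) = w_c/|N_c(b)|^2$ if $a$ is good for $b$ and $\lambda(a,b) = 1$ otherwise. By (a), we always have $\lambda(a,b) \leq 1$. If $\lambda(a,b) > x$, then either $a$ is not good for $b$ or $|N_c(b)| < (w_c/x)^{1/2}$. Hence, by the second inequality in~\eqref{eq:holder}, for $\tau_b \leq x < 1$ and a uniformly random $a \in A$,
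\[ \mathbb{P}[\lambda(a,b) > x] \leq 4\tau_b^{1/11} + (\tau_b/x)^{1/2} \leq 5 (\tau_b/x)^{1/11}. \]
For $x \geq 1$, the probability is zero.

Choose $a_1, \dots, a_{12} \in A$ independently and uniformly at random and let $\lambda(b) = \min_i \lambda(a_i, b)$. Then
\begin{equation} \label{eq:expect}
\mathbb{E}[\lambda(b)] \leq \tau_b + \int_{\tau_b}^{\infty} 5^{12} (\tau_b/x)^{12/11} \, dx = (1 + 11 \cdot 5^{12}) \tau_b.
\end{equation}
Let $Q$ be the set of pairs $(i,c)$ such that $a_i$ sees $c$, so that $|Q| \leq 12r$. For $(i,c) \in Q$, put $Z_{i,c} = N_c(a_i) \cap Z_c$. We claim that, if $\gamma$ is small enough, then with positive probability
\begin{enumerate}[(i)]
\item $\sum_{b \in B} \lambda(b) \leq 1/16$,
\item $\sum_{(i,c) \in Q} 1/\theta_c \leq 1/100$, and
\item $|N_c(z) \cap N_c(z')| \geq \theta_c^4$ for all $(i,c) \in Q$ and all $z, z' \in Z_{i,c}$, including $z = z'$.
\end{enumerate}
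Indeed, the sum in (i) has expectation $O(\gamma)$ by~\eqref{eq:expect}. Since $a_i$ sees $c$ with probability $w_c/|A|$, the sum in (ii) has expectation at most $12\gamma^{1/11}$ by~\eqref{eq:allcolours}. If (iii) fails, then some $a_i$ lies in a set $N_c(z) \cap N_c(z')$ with $z, z' \in Z_c$ which has fewer than $\theta_c^4$ elements. This has probability at most $12 \sum_c |Z_c|^2 \theta_c^4/|A| \leq 48\gamma^{1/11}$. The claim follows from Markov's inequality, and we fix $a_1, \dots, a_{12}$ satisfying (i)--(iii). Note that (ii) gives $\theta_c \geq 100$ whenever $(i,c) \in Q$.

\smallskip
\noindent
\emph{Step 3: partitioning $B$.}
Let $Z = \bigcup_{(i,c) \in Q} Z_{i,c}$. For fixed $i$, the sets $Z_{i,c}$ are disjoint, so each vertex lies in at most twelve of the sets $Z_{i,c}$. By Hall's theorem, these sets have pairwise disjoint subsets of sizes $\lfloor |Z_{i,c}|/12 \rfloor$. Extend these subsets to a partition of $Z$ into sets $Z'_{i,c} \subseteq Z_{i,c}$.

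For each $b \in B \setminus Z$, choose $i$ with $\lambda(a_i, b) = \lambda(b)$ and place $b$ in a set $B_{i,c}$, where $c$ is the colour of $a_i b$. By (i), $\lambda(b) < 1$, so $a_i$ is good for $b$. Moreover, $b \notin Z_c$, as otherwise $b \in Z_{i,c}$. It follows from (b) that $a_i$ is $c$-saturated. Thus, whenever $B_{i,c} \neq \emptyset$,
\begin{equation} \label{eq:enough}
|Z'_{i,c}| \geq \theta_c^2/12 - 1 \geq 8\theta_c.
\end{equation}
The sets $B_{i,c} \cup Z'_{i,c}$ with $(i,c) \in Q$ partition $B$. We will cover each non-empty one by a single cycle of colour $c$.

\smallskip
\noindent
\emph{Step 4: building the cycles.}
Fix $(i,c) \in Q$. For $k \geq 1$, let $T_k$ be the set of $b \in B_{i,c}$ with $2^{-k} w_c < |N_c(b)| \leq 2^{1-k} w_c$. These sets partition $B_{i,c}$ and, by (a), $T_k$ is empty unless $2^k \leq 2\theta_c$. Form an auxiliary graph on $T_k$ by joining $b$ and $b'$ when $|N_c(b) \cap N_c(b')| \geq 2^{-2k-1} w_c$. This graph has no independent set of size $2^{k+1}$, since the colour $c$ neighbourhoods of such a set would together contain more than
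\[ 2^{k+1} \cdot 2^{-k} w_c - \binom{2^{k+1}}{2} 2^{-2k-1} w_c \geq w_c \]
vertices. In a partition of a graph into as few paths as possible, taking one endpoint from each path gives an independent set. Hence $B_{i,c}$ has a partition into at most $\sum_{2^k \leq 2\theta_c} 2^{k+1} \leq 8\theta_c$ auxiliary paths. For each edge $bb'$ of a path in $T_k$, we have
\begin{equation} \label{eq:cost}
\frac{1}{|N_c(b) \cap N_c(b')|} \leq \frac{2^{2k+1}}{w_c} \leq \frac{8 w_c}{|N_c(b)|^2} = 8\lambda(b).
\end{equation}

By~\eqref{eq:enough}, we can arrange $B_{i,c} \cup Z'_{i,c}$ in a cyclic order in which the auxiliary paths appear as intervals, each preceded and followed by a vertex of $Z'_{i,c}$. Call each ordered pair $(b,b')$ in which $b'$ is the successor of $b$ a \emph{link}, so that a cyclic order on $t \geq 1$ vertices has exactly $t$ links. For a link $e = (b,b')$, let $D(e) = |N_c(b) \cap N_c(b')|$. The links which are not edges of the auxiliary paths all involve a vertex of $Z'_{i,c}$, so there are at most $2|Z_c| \leq 4\theta_c^3$ of them. Each has $D(e) \geq \theta_c^4$, by (c) and (iii). Summing over the links of all pairs $(i,c)$ and using~\eqref{eq:cost}, (i) and (ii), we get
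\[ \sum_e \frac{1}{D(e)} \leq 8 \sum_{b \in B} \lambda(b) + \sum_{(i,c) \in Q} \frac{4}{\theta_c} < 1. \]

List all the links as $e_1, e_2, \dots$ with $D(e_1) \leq D(e_2) \leq \cdots$. Then $j/D(e_j) \leq \sum_e 1/D(e) < 1$, so $D(e_j) > j$ for each $j$. We may therefore choose greedily, for every link, a different vertex of $A$ joined to both its ends in the appropriate colour. Inserting these vertices turns the cyclic orders into at most $12r$ disjoint monochromatic alternating cycles which cover $B$. (A cyclic order on one vertex becomes an edge.)
\end{proof}

To apply Lemma~\ref{lem:patching}, the greedy part of the proof must make $s(B)$ small, not just $|B|$. For this, we use the following theorem of Bondy and Fan~\cite{BF91}.

\begin{lemma} \label{lem:BF}
Let $G$ be a $2$-edge-connected graph on $N \geq 3$ vertices whose edges have non-negative weights with sum $\sigma$. Then $G$ has a cycle of weight at least $2\sigma/(N-1)$.
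\end{lemma}

\begin{lemma} \label{lem:greedy}
Let the complete bipartite graph between non-empty sets $A$ and $B$ be edge coloured and let $\omega$ be a non-negative weight function on $B$ with total weight $\omega(B)$. Then there is a monochromatic cycle, alternating between $A$ and $B$, whose vertices in $B$ have total weight at least
\[ \frac{|A|}{s(A \cup B)} \cdot \omega(B). \]
\end{lemma}

\begin{proof}
Give each edge $ab$ with $b \in B$ the weight $\omega(b)$, so the edge weights sum to $|A| \omega(B)$. Split the graph formed by the edges of each colour into its blocks, each of which is a single edge or $2$-connected. For a fixed colour, the sum of $|V(G)| - 1$ over its blocks $G$ is at most the number of vertices that see this colour. The sum over the blocks of all colours is thus at most $s(A \cup B)$. Hence some block $G$ has total edge weight $\sigma$ with
\[ \frac{\sigma}{|V(G)| - 1} \geq \frac{|A| \omega(B)}{s(A \cup B)}. \]
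If $G$ is a single edge, it is the required cycle. Otherwise, apply Lemma~\ref{lem:BF} to $G$ and note that the edge weight of the resulting cycle is twice the weight of its vertices in $B$.
\end{proof}

For local colourings, this gives the usual greedy bound (compare~\cite[Corollary 2.5]{CS16}).

\begin{corollary} \label{cor:greedy}
Let $\rho \geq 1$ and let $t$ be a positive integer. In a $\rho$-locally coloured complete graph on a vertex set $U$, there are at most $t$ disjoint monochromatic cycles which cover all but at most $e^{-t/3\rho} |U|$ vertices.
\end{corollary}

\begin{proof}
It is enough to find one cycle with at least $|U|/3\rho$ vertices and iterate. This is trivial if $|U| \leq 1$. Otherwise, split $U$ as evenly as possible into $A$ and $B$, so that $|A||B| \geq 2|U|^2/9$. Lemma~\ref{lem:greedy} with unit weights gives a cycle with at least $2|A||B|/(\rho|U|) \geq |U|/3\rho$ vertices.
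\end{proof}

It remains to find the absorbing graph. The triangle cycles used in~\cite{EGP91, CS16} are not bipartite, so their Ramsey numbers are exponential in the number of colours. We use a bipartite graph of bounded degree instead. It is built from the template behind Montgomery's distributive absorption method~\cite{M19}, which we quote in the form given in~\cite[Lemma 4.2]{MPS21}.

\begin{lemma} \label{lem:template}
There is $m_0 \geq 1$ such that, for every integer $m \geq m_0$, there is a bipartite graph $T$ of maximum degree at most $100$ with vertex classes $X$ and $Y \cup F$, where $Y \cap F = \emptyset$, $|X| = 3m$ and $|Y| = |F| = 2m$, such that $T$ has a perfect matching between $X$ and $Y \cup F'$ for every $F' \subseteq F$ of size $m$.
\end{lemma}

Write $X = \{x_1, \dots, x_{3m}\}$, with indices taken modulo $3m$. Define a graph $H_m$ whose vertices are those of $Y \cup F$ together with new vertices $x_i^-$, $x_i^+$ and $u_i$ for each $i$. Join both $x_i^-$ and $x_i^+$ to all neighbours of $x_i$ in $T$, and join $u_i$ to $x_i^+$ and $x_{i+1}^-$. Then $H_m$ is bipartite, has $13m$ vertices and has maximum degree at most $200$. We call $F$ its \emph{flexible set}. If any $m$ vertices of $F$ are deleted from $H_m$, the remaining graph has a spanning cycle. Indeed, $T$ has a perfect matching $\{x_i y_i\}$ between $X$ and the rest of $Y \cup F$, and we may take the cycle
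\[ x_1^- y_1 x_1^+ u_1 \, x_2^- y_2 x_2^+ u_2 \cdots x_{3m}^- y_{3m} x_{3m}^+ u_{3m}. \]

We embed $H_m$ using a theorem of Fox and Sudakov~\cite[Theorem 1.1]{FS09}.

\begin{lemma} \label{lem:FS}
Let $H$ be a bipartite graph with $h$ vertices and maximum degree at most $\Delta$, where $\Delta \geq 1$, and let $0 < \epsilon \leq 1$. Every graph with $N \geq 8\Delta \epsilon^{-\Delta} h$ vertices and at least $\epsilon \binom{N}{2}$ edges contains a copy of $H$.
\end{lemma}

\begin{lemma} \label{lem:absorber}
Let $r \geq 2$ and $m_0 \leq m \leq n/r^{700}$. Every $4r$-locally coloured complete graph on $\ell \geq 3n/4$ vertices contains a monochromatic copy of $H_m$.
\end{lemma}

\begin{proof}
We find a dense colour by the averaging argument of~\cite[Lemma 2.4]{CS16}. Let $e_c$ be the number of edges of colour $c$ and $v_c$ the number of vertices which see $c$. Since $\sum_c e_c = \binom{\ell}{2}$ and $\sum_c v_c \leq 4r\ell$, some colour has $2e_c/v_c \geq (\ell - 1)/4r$. For this colour, $v_c \geq \ell/4r$ and $e_c \geq \frac{1}{4r} \binom{v_c}{2}$. As $r \geq 2$,
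\[ v_c \geq \frac{3 r^{700} m}{16 r} \geq 8 \cdot 200 \cdot (4r)^{200} \cdot 13m, \]
so Lemma~\ref{lem:FS} applies.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume that $n \geq 2$. Throughout, $s(v)$ is the number of colours seen by $v$ in the whole of $K_n$, so $s(v) \geq 1$ and $s(V(K_n)) \leq rn$. Let $L$ be the set of vertices with $s(v) \leq 4r$ and let $M$ be its complement. Then $|M| \leq n/4$. Put
\[ m = \lfloor n/r^{700} \rfloor, \qquad t = \lceil C_0 r \log r \rceil, \qquad \xi = e^{-t/12r} \leq r^{-C_0/12}, \]
where $C_0$ is a sufficiently large absolute constant. If $m \geq m_0$, use Lemma~\ref{lem:absorber} to find a monochromatic copy of $H_m$ in $L$, with vertex set $W$ and flexible set $F$. Otherwise, let $W = \emptyset$. In both cases, $|W| \leq n/4$.

We first cover most of $M$. Apply Lemma~\ref{lem:greedy} $t$ times, or until $M$ is covered, taking $B$ to be the uncovered part of $M$, $A$ to be the uncovered part of $L \setminus W$ and $\omega = s$. The cycles alternate, so they use at most $|M| \leq n/4$ vertices of $L \setminus W$ in total. Thus $|A| \geq n/4$ at every step, while $s(A \cup B) \leq rn$. Each cycle therefore removes at least a $1/4r$ proportion of $s(B)$, and we end with $s(B) \leq e^{-t/4r} rn \leq \xi rn$.

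Next, apply Corollary~\ref{cor:greedy} with $\rho = 4r$ to the uncovered part of $L \setminus W$. This uses at most $t$ further cycles and leaves at most $\xi n$ vertices, each with $s(v) \leq 4r$. The set $B_0$ of all uncovered vertices outside $W$ now satisfies
\[ |B_0| \leq s(B_0) \leq 5\xi rn. \]
If $m < m_0$, then $n < m_0 r^{700}$, so $|B_0| < 1$ by the choice of $C_0$ and we are done. We may thus assume that $m \geq m_0$, in which case $s(B_0) \leq 10 \xi r^{701} m \leq m$.

We must now cover $B_0$ while using exactly $m$ vertices of $F$. Choose $R \subseteq F$ with $|R| = m - |B_0|$. By Corollary~\ref{cor:greedy}, at most $t$ disjoint monochromatic cycles inside $R$ cover all but at most $\xi m$ of its vertices. Taking one more single vertex as a cycle if necessary, we may assume that the number left uncovered is even, say $2k$. Let $B$ consist of $B_0$ and $k$ of these $2k$ vertices, and let $A = F \setminus R$. Then $|A| \geq m$, every vertex of $A$ sees at most $4r$ colours and, by the choice of $C_0$,
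\[ s(B) \leq 10 \xi r^{701} m + 4 \xi r m \leq \gamma (4r)^{-10} |A|. \]
By Lemma~\ref{lem:patching}, $B$ can be covered by at most $48r$ disjoint monochromatic cycles, which use exactly $|B| = |B_0| + k$ vertices of $A$. The number of vertices of $F$ covered so far is
\[ (m - |B_0| - 2k) + k + (|B_0| + k) = m. \]
Every vertex outside $W$ has been covered and no vertex of $W \setminus F$ has been used, so one monochromatic cycle spans what remains. In total, we have used at most $3t + 48r + 2 = O(r \log r)$ cycles.
\end{proof}

\section{The lower bound} \label{sec:lower}

In this section, we prove Theorem~\ref{thm:lower}. Our starting point is the construction of Li and Wang~\cite{LW26}. They split the vertices into ordered classes, and each vertex picks at random a different colour for its edges to each earlier class. In their colouring, a single monochromatic component contains almost all of some class. We avoid this by letting the earlier endpoint of an edge make a second random choice, which depends on the choice of the later endpoint. The edges between classes then split into complete bipartite graphs which are small on both sides.

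Let $m = 2^k$, where $k$ is sufficiently large, and let $n \geq m^4$. Let $P = \mathbb{F}_2^{k+3}$ and fix distinct linear subspaces $P_1, \dots, P_m$ of $P$ of codimension one. Thus $|P| = 8m$, $|P_i| = 4m$ and $|P_i \setminus P_j| = 2m$ for all $i \neq j$. Writing $[m] = \{1, \dots, m\}$, we let each of the $n$ vertices $v$ make the following choices, independently of the other vertices. Each choice is uniform among the options available at that point.

\begin{enumerate}[(1)]
\item Choose an index $j \in [m]$ and a label $\ell_v \in \mathbb{Z}_{m^2}$. The vertex joins the class $V_j$.
\item For $i = 1, \dots, j-1$ in turn, choose a pair $(p_v(i), h_v(i)) \in (P_i \setminus P_j) \times [m]$, subject to $p_v(i)$ being different from $p_v(1), \dots, p_v(i-1)$.
\item For each $p \in P_j$ and for $h = 1, \dots, m$ in turn, choose $g_v(p,h) \in [2m]$, different from $g_v(p,1), \dots, g_v(p,h-1)$.
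\end{enumerate}
There are always at least $m^2$ options for each choice in (2) and at least $m$ options for each choice in~(3).

If $u$ and $v$ lie in the same class, give $uv$ the colour $\ell_u + \ell_v \in \mathbb{Z}_{m^2}$. If $u \in V_i$ and $v \in V_j$ with $i < j$, let $(p,h) = (p_v(i), h_v(i))$ and give $uv$ the colour
\[ (p, g_u(p,h)) \in P \times [2m]. \]
This is well defined because $p \in P_i$. Altogether, we use at most $m^2 + 16m^2 = 17m^2$ colours.

For $i \in [m]$, $p \in P_i$, $h \in [m]$ and $q \in [2m]$, the \emph{cell} $(i,p,h,q)$ is the complete bipartite graph between
\[ X(i,p,h,q) = \{u \in V_i : g_u(p,h) = q\} \]
and
\[ Y(i,p,h) = \{v \in V_{i+1} \cup \dots \cup V_m : (p_v(i), h_v(i)) = (p,h)\}. \]
There are $8m^4$ cells. Every edge between different classes lies in a cell, and all edges of the cell $(i,p,h,q)$ have colour $(p,q)$.

\begin{lemma} \label{lem:cells}
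Distinct cells of the same colour are vertex disjoint.
\end{lemma}

\begin{proof}
Fix a colour $(p,q)$ and a vertex $v \in V_j$. If $p \in P_j$, then $v$ lies in no set $Y(i,p,h)$, by (2), and in at most one set $X(i,p,h,q)$, since this needs $i = j$ and the values $g_v(p,h)$ are distinct for different $h$. If $p \notin P_j$, then $v$ lies in no set $X(i,p,h,q)$ and in at most one set $Y(i,p,h)$, since the values $p_v(i)$ are distinct for different $i$.
\end{proof}

Let $K = k/8$. Call a family of at most $Km^2$ cells \emph{spread} if at most $m^2/2$ of its members have any given first coordinate $i$ and at most $m/2$ have any given first three coordinates $(i,p,h)$. The next lemma is a coupon collector estimate for such families.

\begin{lemma} \label{lem:spread}
With positive probability, all of the following hold.
\begin{enumerate}[(a)]
\item In each class, at most $2n/m^3$ vertices have any given label. In particular, $|V_i| \leq 2n/m$ for all $i$.
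\item Every set $Y(i,p,h)$ has at most $2n/m^2$ vertices.
\item For every spread family, at least $n/(2\sqrt{m})$ vertices lie in none of its cells.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex has a given class and label with probability $1/m^3$, and lies in a given set $Y(i,p,h)$ with probability at most $1/m^2$. Since $n \geq m^4$, Chernoff's inequality and a union bound show that (a) or (b) fails with probability $O(m^3 e^{-m/3})$.

For (c), fix a spread family $\mathcal{F}$. Let $f_i$ be the number of its members with first coordinate $i$ and $f_{i,p,h}$ the number with first three coordinates $(i,p,h)$. Consider a vertex $v$ and condition on $v \in V_j$. Whatever the earlier choices, the choice made for $i$ in (2) puts $v$ into a cell of $\mathcal{F}$ with probability at most $f_i/m^2 \leq 1/2$. Similarly, the choice made for $(p,h)$ in (3) does so with probability at most $f_{j,p,h}/m \leq 1/2$. These are the only ways for $v$ to enter a cell. As $1 - x \geq 4^{-x}$ for $0 \leq x \leq 1/2$, the conditional probability that $v$ avoids every cell of $\mathcal{F}$ is at least
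\[ \prod_{i < j} \left(1 - \frac{f_i}{m^2}\right) \prod_{p \in P_j,\, h \in [m]} \left(1 - \frac{f_{j,p,h}}{m}\right) \geq 4^{-K - f_j/m}. \]
The average of $f_j/m$ over $j \in [m]$ is at most $K$. By convexity, the unconditional probability is therefore at least $4^{-2K} = m^{-1/2}$.

The vertices make their choices independently, so, by Chernoff's inequality, (c) fails for $\mathcal{F}$ with probability at most $\exp(-n/(8\sqrt{m})) \leq \exp(-m^{7/2}/8)$. There are at most $(8m^4+1)^{Km^2} = \exp(O(m^2 \log^2 m))$ spread families, so a union bound completes the proof.
\end{proof}

It remains to show that a family of disjoint paths gains little by using cells which are not spread.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By decreasing $c$, we may assume that $r$ is large. Let $m = 2^k$ be the largest power of two with $17m^2 \leq r$. Then $m^2 > r/68$ and $n \geq r^2 \geq m^4$. Fix an outcome of the construction satisfying Lemma~\ref{lem:spread}. Since $Km^2 = \Omega(r \log r)$, it is enough to show that no collection of at most $Km^2$ disjoint monochromatic paths covers all the vertices. Consider such a collection.

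A path with a colour from $\mathbb{Z}_{m^2}$ stays inside one class and uses at most two labels, so it has at most $4n/m^3$ vertices. The same bound holds for a path with one vertex. Together, the paths of these two kinds cover at most $4Kn/m$ vertices.

By Lemma~\ref{lem:cells}, each of the other paths is a subgraph of a single cell. Having at least one edge, it has at least a third of its vertices on each side of that cell. Let $\mathcal{F}$ be the family of cells containing these paths, so that $|\mathcal{F}| \leq Km^2$. Call an index $i$ \emph{heavy} if it is the first coordinate of more than $m^2/2$ cells of $\mathcal{F}$. Call a triple $(i,p,h)$ \emph{heavy} if it forms the first three coordinates of more than $m/2$ cells of $\mathcal{F}$. There are at most $2K$ heavy indices and at most $2Km$ heavy triples.

Since the paths are disjoint, those lying in cells with a given first coordinate $i$ cover at most $3|V_i| \leq 6n/m$ vertices in total. Likewise, those lying in cells with given first three coordinates $(i,p,h)$ cover at most $3|Y(i,p,h)| \leq 6n/m^2$ vertices. Hence the paths lying in cells with a heavy index or a heavy triple cover at most
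\[ 2K \cdot \frac{6n}{m} + 2Km \cdot \frac{6n}{m^2} = \frac{24Kn}{m} \]
vertices.

The remaining cells of $\mathcal{F}$ form a spread family, so at least $n/(2\sqrt{m})$ vertices lie in none of them. The number of vertices covered by no path is therefore at least
\[ \frac{n}{2\sqrt{m}} - \frac{28Kn}{m} \geq \frac{n}{4\sqrt{m}} > 0, \]
where we used that $K = \frac{1}{8} \log_2 m$ and that $m$ is large.
\end{proof}

\section{Concluding remarks} \label{sec:conclude}

\noindent
{\bf Complete bipartite graphs.}
Haxell~\cite{H97} showed that every $r$-coloured $K_{n,n}$ has a partition into $O((r \log r)^2)$ monochromatic cycles. This was improved to $O(r^2 \log r)$ by Peng, R\"odl and Ruci\'nski~\cite{PRR02} and, for large $n$, to $4r^2$ by Lang and Stein~\cite{LS17}, whose result also covers local colourings. Li and Wang~\cite{LW26} proved a lower bound of $\Omega(r \log r)$. The lemmas of Section~\ref{sec:upper} give a matching upper bound.

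\begin{theorem}
For all $r \geq 2$ and all $n$, the vertex set of every $r$-locally coloured $K_{n,n}$ has a partition into $O(r \log r)$ monochromatic cycles.
\end{theorem}

\begin{proof}
Let $V_1$ and $V_2$ be the two sides and take $m$, $t$ and $\xi$ as in the proof of Theorem~\ref{thm:upper}. By Lemma~\ref{lem:greedy}, between any two sets of size $u \geq 1$ on opposite sides there is a monochromatic alternating cycle covering at least $u/2r$ vertices of each. So $t$ such cycles cover all but at most $\xi u$ vertices of each set. If $m < m_0$, then $\xi n < 1$ and we are done.

Otherwise, let $H$ consist of two copies of $H_m$ and one edge between their flexible sets. This graph is connected and bipartite, has maximum degree at most $201$ and has $13m$ vertices on each side. Averaging as in Lemma~\ref{lem:absorber} gives a colour with $v_c \geq n/r$ and $e_c \geq \frac{1}{2r} \binom{v_c}{2}$. By Lemma~\ref{lem:FS}, there is a monochromatic copy of $H$, with flexible sets $F_1 \subseteq V_1$ and $F_2 \subseteq V_2$.

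Use at most $t$ cycles to cover the vertices outside $H$, apart from sets $B_i \subseteq V_i$ of the same size $b \leq \xi n$. Choose $R_i \subseteq F_i$ of size $m - b$. Using at most $t$ cycles and one further edge between $R_1$ and $R_2$, cover all but $2k \leq \xi m$ vertices of each. For $i = 1, 2$, apply Lemma~\ref{lem:patching} with $A = F_{3-i} \setminus R_{3-i}$ to cover $B_i$ and $k$ of the remaining vertices of $R_i$. This is possible because $r(b+k) \leq \gamma r^{-10} m$ when $C_0$ is large. Exactly $(m - b - 2k) + k + (b + k) = m$ vertices of each $F_i$ have now been used, so two more cycles complete the partition.
\end{proof}

\noindent
{\bf Small complete graphs.}
Some lower bound on $n$ is needed in Theorem~\ref{thm:lower}. For $n \geq 2r$, Corollary~\ref{cor:greedy} covers all but $r$ vertices of an $r$-locally coloured $K_n$ with $O(r \log(n/r))$ cycles, which is $o(r \log r)$ when $n = r^{1+o(1)}$. We do not know whether $r \log (n/r)$ is the correct order throughout the range $2r \leq n \leq r^2$.

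\vspace{3mm}
\noindent
{\bf The leading constant.}
The constants in Theorems~\ref{thm:upper} and~\ref{thm:lower} are far apart. It remains open whether, for large $n$, the number of cycles needed is asymptotic to a constant multiple of $r \log r$ and, if so, whether this constant is the same for ordinary, local and mean colourings.

\begin{thebibliography}{99}

\bibitem{BT10}
S. Bessy and S. Thomass\'e, Partitioning a graph into a cycle and an anticycle: a proof of Lehel's conjecture, {\it J. Combin. Theory Ser. B} {\bf 100} (2010), 176--180.

\bibitem{BLMMPRS26}
C. Bir\'o, R. Lang, R. R. Martin, G. O. Mota, A. Pokrovskiy, M. Ruszink\'o and G. N. S\'ark\"ozy, Monochromatic cycle partitions in $3$-mean edge-colourings, preprint (2026), arXiv:2607.29336.

\bibitem{BF91}
J. A. Bondy and G. Fan, Cycles in weighted graphs, {\it Combinatorica} {\bf 11} (1991), 191--205.

\bibitem{C92}
Y. Caro, On several variations of the Tur\'an and Ramsey numbers, {\it J. Graph Theory} {\bf 16} (1992), 257--266.

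\bibitem{CS16}
D. Conlon and M. Stein, Monochromatic cycle partitions in local edge colourings, {\it J. Graph Theory} {\bf 81} (2016), 134--145; arXiv:1403.5975.

\bibitem{EGP91}
P. Erd\H{o}s, A. Gy\'arf\'as and L. Pyber, Vertex coverings by monochromatic cycles and trees, {\it J. Combin. Theory Ser. B} {\bf 51} (1991), 90--95.

\bibitem{FS09}
J. Fox and B. Sudakov, Density theorems for bipartite graphs and related Ramsey-type results, {\it Combinatorica} {\bf 29} (2009), 153--196.

\bibitem{FS11}
J. Fox and B. Sudakov, Dependent random choice, {\it Random Structures Algorithms} {\bf 38} (2011), 68--99.

\bibitem{GRSS06}
A. Gy\'arf\'as, M. Ruszink\'o, G. N. S\'ark\"ozy and E. Szemer\'edi, An improved bound for the monochromatic cycle partition number, {\it J. Combin. Theory Ser. B} {\bf 96} (2006), 855--873.

\bibitem{H97}
P. E. Haxell, Partitioning complete bipartite graphs by monochromatic cycles, {\it J. Combin. Theory Ser. B} {\bf 69} (1997), 210--218.

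\bibitem{LS17}
R. Lang and M. Stein, Local colourings and monochromatic partitions in complete bipartite graphs, {\it European J. Combin.} {\bf 60} (2017), 42--54.

\bibitem{LW26}
H. Li and L. Wang, Superlinear lower bounds for monochromatic path partitions, preprint (2026), arXiv:2608.09895.

\bibitem{M19}
R. Montgomery, Spanning trees in random graphs, {\it Adv. Math.} {\bf 356} (2019), 106793.

\bibitem{MPS21}
R. Montgomery, A. Pokrovskiy and B. Sudakov, A proof of Ringel's conjecture, {\it Geom. Funct. Anal.} {\bf 31} (2021), 663--720; arXiv:2001.02665.

\bibitem{PRR02}
Y. Peng, V. R\"odl and A. Ruci\'nski, Holes in graphs, {\it Electron. J. Combin.} {\bf 9} (2002), Research Paper 1.

\bibitem{P14}
A. Pokrovskiy, Partitioning edge-coloured complete graphs into monochromatic cycles and paths, {\it J. Combin. Theory Ser. B} {\bf 106} (2014), 70--97.

\bibitem{S20}
G. N. S\'ark\"ozy, Monochromatic partitions in local edge colorings, {\it Acta Math. Hungar.} {\bf 161} (2020), 412--421.

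\end{thebibliography}

\end{document}
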